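\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,vmargin=2.7cm,hmargin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\p{\mathbb P}
\def\e{\varepsilon}
\def\dd{\,{\rm d}}
\def\LL{\mathcal L}
\def\MM{\mathcal M}
\def\HH{\mathcal H}
\def\X{\mathcal X}
\def\ba{\bar\alpha}
\def\bb{\bar\beta}
\def\bu{\bar u}
\def\one{{\bf 1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title[Regularization and selection by a local noise]{A local noise prevents wave breaking and selects the dissipative solution of the Camassa--Holm equation}
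\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We add It\^o white noise to the coefficient of the stretching term in the Camassa--Holm equation and in its analogues with higher order nonlinearities. The noise is local: it is a polynomial in $u$, $u_x$, $u_{xx}$ times one Brownian motion, and it contains no norm of the solution. We prove that it prevents wave breaking almost surely, for every nonzero intensity and for smooth decaying data of any size. For the Camassa--Holm equation we then let the intensity tend to zero. The smooth random solutions converge, also after the deterministic wave has broken, to the dissipative weak solution of Bressan and Constantin. The convergence is strong in $L^2(0,T;H^1)$, and every dissipative solution with $H^1$ data is such a limit. For smooth data the error in $C([0,T];L^2)$ is exactly of the order of the noise intensity.
\end{abstract}

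\maketitle

\section{Introduction and main results}

Let $k\ge1$ be an integer, let $\sigma\in\R$, and let $W$ be a real Brownian motion. This paper concerns the It\^o equation
\begin{equation}\label{main}
{\rm d}m+\big[u^km_x+(k+1)u^{k-1}u_xm\big]\dd t=\sigma\,u^{k-1}u_xm\dd W,\qquad m=u-u_{xx},\quad x\in\R .
\end{equation}
For $\sigma=0$ it is the generalized Camassa--Holm equation, whose first two cases are the Camassa--Holm (CH) equation \cite{CH} and the Novikov equation \cite{No}. The noise comes from replacing the constant $k+1$ by $k+1-\sigma\dot W$.

Smooth solutions of the CH equation can break, meaning that the slope becomes unbounded in finite time \cite{CE1}. They can be continued afterwards as weak solutions, but in many ways. The conservative solution \cite{BC1} recovers the energy that concentrates at breaking, and the dissipative solution \cite{XZ,BC2} discards it. Regularization by noise therefore raises two questions.
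\begin{itemize}
\item Can a noise that acts locally in space, as the terms of the equation do, prevent breaking?
\item If so, do the smooth random solutions converge beyond the breaking time as the noise vanishes, and which weak solution do they select?
\end{itemize}
Theorem \ref{Thm1} answers the first question for all $k$, and Theorem \ref{Thm2} answers the second for the CH equation.

Our starting point is the work of Miao, Rohde and Tang \cite{MRT}. They develop the local theory for general multiplicative noise, prove global existence under a Lyapunov condition, and present this as a first step towards identifying the noises that regularize CH type equations. Their example is a multiple of $(1+\|u\|_{W^{1,\infty}})^\vartheta u\dd W$. Related results were obtained for CH type equations in \cite{RT,RTW,APT}, and for the Euler equations and other fluid models in \cite{BMX,Ba,CL}. In these works the regularizing coefficient contains a norm of the solution, so that steepening at one point turns on a strong noise everywhere. This matters for the second question. We show in Sect.~\ref{sec:example} that, as its intensity vanishes, the example of \cite{MRT} extinguishes the whole wave at the first breaking time.

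Transport noise is local. When it is strong and suitably chosen, it prevents blow-up with high probability in viscous equations \cite{FL,Ag}. For the inviscid CH equation with transport noise, however, Crisan and Holm \cite{CrH} found breaking with positive probability. Global weak solutions of stochastic CH equations are constructed in \cite{GHKP,LYZ}.

Selection by vanishing noise is known for certain ordinary differential equations \cite{BB}, for linear transport equations \cite{AF,CLP}, and for examples of curvature flow \cite{DLN}. We know of no earlier noise that has been shown both to keep the solutions of a CH type equation smooth and to select a weak solution beyond breaking.

\subsection{Notations}
We work on a filtered probability space $(\Omega,\{\mathcal F_t\}_{t\ge0},\p)$ satisfying the usual conditions. Function spaces are over $\R$, and $\|\cdot\|_p$ is the $L^p$-norm. We write $x_+=\max\{x,0\}$ and $G(x)=\frac12{\rm e}^{-|x|}$, so that $u=G\star m$. In terms of $u$, the Cauchy problem for \eqref{main} is
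\begin{equation}\label{velocity}
{\rm d}u+\big[u^ku_x+F(u)\big]\dd t=\sigma h(u)\dd W,\qquad u(0)=u_0,
\end{equation}
where $F=F_1+F_2+F_3$, $h=\frac1{k+1}F_1-\frac1{2k-1}F_2+F_3$, and
\[
F_1(u)=\partial_xG\star u^{k+1},\quad F_2(u)=\tfrac{2k-1}2\,\partial_xG\star(u^{k-1}u_x^2),\quad F_3(u)=\tfrac{k-1}2\,G\star(u^{k-2}u_x^3).
\]
When $k=1$ we have $F(u)=P[u]_x$ and $h(u)=\frac12R[u]_x$, with
\[
P[u]:=G\star\big(u^2+\tfrac12u_x^2\big),\qquad R[u]:=G\star(u^2-u_x^2).
\]
Initial data are deterministic.

\subsection{Definitions and known results}

\begin{Definition}
Let $s>3/2$. A maximal solution of \eqref{velocity} consists of a stopping time $\tau^*>0$ and an adapted process $u\in C([0,\tau^*);H^s)$ that satisfies the integral form of \eqref{velocity}, with $\limsup_{t\to\tau^*}\|u(t)\|_{H^s}=\infty$ on $\{\tau^*<\infty\}$. It is global if $\tau^*=\infty$ almost surely.
\end{Definition}

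The estimates of \cite[Lemma A.5]{MRT} hold for each $F_i$, and hence for $h$. Thus, for $s>3/2$, the map $h$ is Lipschitz on bounded subsets of $H^s$, and $\|h(u)\|_{H^s}\le C\|u\|^k_{W^{1,\infty}}\|u\|_{H^s}$. For $1/2<s\le3/2$ it is Lipschitz in the $H^s$-norm on bounded subsets of $H^{s+1}$. These are the hypotheses of \cite[Theorem 1.1]{MRT}, which gives the following.

\begin{Proposition}[\cite{MRT}]\label{local}
For $s>3/2$ and $u_0\in H^s$, problem \eqref{velocity} has a unique maximal solution. Almost surely on $\{\tau^*<\infty\}$, we have $\limsup_{t\to\tau^*}\|u(t)\|_{W^{1,\infty}}=\infty$.
\end{Proposition}

We also need the construction of dissipative solutions of the deterministic CH equation. Bars will always refer to such a solution.

\begin{Proposition}[\cite{BC2}]\label{BC}
Let $\bu_0\in H^1$. The equation $\bu_t+\bu\bu_x+P[\bu]_x=0$ has a global weak solution with $\bu(0)=\bu_0$ that is Lipschitz in time with values in $L^2$ and satisfies
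\begin{equation}\label{admissible}
\|\bu(t)\|_{H^1}\le\|\bu_0\|_{H^1},\qquad \bu_x(t,x)\le C(1+1/t).
\end{equation}
It has characteristics $\bar y(t,\xi)$ with the following properties. Put
\[
\bar U=\bu\circ\bar y,\qquad \bar P=P[\bu]\circ\bar y,\qquad \bar Q=P[\bu]_x\circ\bar y,\qquad \bar N=\bar U^2-\bar P .
\]
\begin{enumerate}[label={\bf(\roman*)}]
\item We have $\bar y(0,\xi)=\xi$, $\bar y_t=\bar U$ and $\bar U_t=-\bar Q$.
\item For almost every $\xi$, let $(\ba,\bb)$ solve
\begin{equation}\label{detODE}
\ba_t=\tfrac12\bb,\qquad \bb_t=\bar N\ba,\qquad (\ba,\bb)(0)=(1,\bu_0'(\xi))
\end{equation}
up to the first zero $\tau(\xi)\in(0,\infty]$ of $\ba$, and set $\ba=\bb=0$ for $t\ge\tau(\xi)$. Then $\bar y(t,\cdot)$ and $\bar U(t,\cdot)$ are locally absolutely continuous, with $\bar y_\xi=\ba^2$ and $\bar U_\xi=\ba\bb$.
\end{enumerate}
\end{Proposition}

We call $\bu$ \emph{the dissipative solution}. In \cite{BC2}, system \eqref{detODE} is written in the polar variables $2\arctan(\bb/\ba)$ and $\ba^2+\bb^2$, and the label is $\int_0^\xi(1+\bu_0'^2)\dd x$ in place of $\xi$. Jamr\'oz \cite{Ja} showed that \eqref{admissible} characterizes $\bu$ among weak solutions; see also \cite{Gr}. So $\bu$ is also the vanishing viscosity limit of \cite{XZ}. Our proofs do not use this uniqueness theorem.

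\subsection{Main results and remarks}

\begin{Theorem}[A local noise prevents breaking]\label{Thm1}
Let $k\ge1$, $\sigma\ne0$ and $s>5/2$. Let $u_0\in H^s$, and assume that $m_0:=u_0-u_0''\in L^{1+1/k}$, which is automatic when $k=1$. Then the solution of \eqref{velocity} is global. If $m_0\in L^1$, then for all $\lambda>0$,
\begin{equation}\label{L1bound}
\p\Big\{\sup_{t\ge0}{\rm e}^{-t/\sigma^2}\|m(t)\|_1>\lambda\|m_0\|_1\Big\}\le\lambda^{-1/2}.
\end{equation}
\end{Theorem}

\begin{Theorem}[Vanishing noise selects the dissipative solution]\label{Thm2}
Let $k=1$, $s>5/2$ and $T>0$. Let $\bu$ be the dissipative solution with datum $\bu_0\in H^1$. For $\sigma\ne0$, let $u^\sigma$ be the global solution of \eqref{velocity} with datum $u_0^\sigma\in H^s$, and put
\[
\delta:=|\sigma|\big(1+\|\partial_xu_0^\sigma\|_\infty\big)+\|u_0^\sigma-\bu_0\|_{H^1}.
\]
\begin{enumerate}[label={\bf(\roman*)}]
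\item $($Error estimate$)$ There is a constant $C=C(T,\|\bu_0\|_{H^1})$ such that the error
\[
\mathrm{Err}:=\sup_{t\le T}\Big(\|u^\sigma-\bu\|_2+\|u^\sigma-\bu\|_\infty^2\Big)+\int_0^T\Big|\|u^\sigma\|_{H^1}^2-\|\bu\|^2_{H^1}\Big|\dd t
\]
satisfies
\[
\p\{\mathrm{Err}>\lambda\delta\}\le C\big(\lambda^{-1}+\delta^{1/2}\big)\qquad\text{for all }\lambda>0 .
\]
\item $($Selection$)$ If $\delta\to0$ as $\sigma\to0$, then $u^\sigma\to\bu$ in probability in
\[
C([0,T];L^2\cap L^\infty)\cap L^2(0,T;H^1).
\]
This holds for every $\bu_0\in H^1$ if $u_0^\sigma$ is its mollification at scale $|\sigma|$.
\item $($Sharp rate$)$ If $u_0^\sigma=\bu_0\in H^s\setminus\{0\}$, then
\[
\lim_{\lambda\to\infty}\liminf_{\sigma\to0}\ \p\Big\{\lambda^{-1}|\sigma|\le\sup_{t\le T}\|u^\sigma-\bu\|_2\le\lambda|\sigma|\Big\}=1 .
\]
\end{enumerate}
\end{Theorem}

Nothing is assumed about when, where or how often $\bu$ breaks.

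\begin{Remark}\label{mechanism}
We describe the mechanisms behind the two theorems.
\begin{enumerate}[label={$\bf(\arabic*)$}]
\item Equation \eqref{main} can be written as
\begin{equation}\label{conservation}
{\rm d}m+(u^km)_x\dd t=u^{k-1}u_xm\,(\sigma\dd W-{\rm d}t).
\end{equation}
After a Girsanov transformation, the mass of $|m|$ between two characteristics is a nonnegative local martingale, and so it cannot explode. That this mass controls the slope is the basis of the deterministic theory for $m_0\ge0$ \cite{CE2}. The nearest precedent for our noise is finite-dimensional: Mao, Marion and Renshaw \cite{MMR} suppress explosion in Lotka--Volterra systems by randomizing the interaction coefficients. Girsanov's theorem was used to absorb an inviscid nonlinearity in \cite{BFM}.

\item The following heuristic explains the selection. Let $k=1$ and $\e=\sigma/2$, and ignore the nonlocal terms. Along a characteristic with negative slope, $r=-1/u_x$ then solves
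\[
{\rm d}r=\Big(-\frac12+\frac{\e^2}{r}\Big)\dd t+\e\dd W .
\]
Without noise, $r$ reaches zero and the wave breaks. With noise, $r$ is a three-dimensional Bessel process with drift, and it stays positive and of order $\e^2$. Neighbouring characteristics then approach each other at a rate of order $\e^{-2}$, and the energy between them disappears.

\item The main difficulty is that the noise does not conserve energy. The slope has bursts with heavy tails, and in the model above the It\^o correction $\e^2u_x^4$ has infinite expectation. The bursts act on all other characteristics through the nonlocal terms. We follow each random characteristic while it stays close to the deterministic one, and afterwards we bound its influence by a Lyapunov function. The bursts are controlled through the quadratic variation of martingales that are bounded on one side only.
\end{enumerate}
\end{Remark}

\begin{Remark}
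We add two comments on the scope of the results.
\begin{enumerate}[label={$\bf(\arabic*)$}]
\item Global existence persists if $k+1$ in \eqref{main} is replaced by any $b\in\R$. On $[0,T]$ the new equation is \eqref{main} driven by $W_t-(b-k-1)t/\sigma$, which is a Brownian motion under an equivalent measure. This covers the whole $b$-family, including the Degasperis--Procesi equation.
\item The proofs depend on the It\^o interpretation of the noise. For $k\ge2$, Theorem \ref{Thm1} has a decay assumption that \cite[Theorem 1.3]{MRT} does not need, and we do not identify the zero-noise limit.
\end{enumerate}
\end{Remark}

Sect.~\ref{sec:global} proves Theorem \ref{Thm1}. Sect.~\ref{sec:lagrange} introduces the Lagrangian variables and the Lyapunov functions, and Sect.~\ref{sec:selection} proves Theorem \ref{Thm2}. Sect.~\ref{sec:example} treats norm-dependent noise. Two auxiliary lemmas are in the appendix.

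\section{Proof for Theorem \ref{Thm1}}\label{sec:global}

\subsection{The momentum along characteristics}
Let $(u,\tau^*)$ be the maximal solution. For $t<\tau^*$, define $y$ by $y_t=u^k(t,y)$ and $y(0,\xi)=\xi$. Since $s>5/2$, the map $y(t,\cdot)$ is an increasing diffeomorphism of $\R$ and $m$ is continuous. Put
\[
n=(m\circ y)\,y_\xi,\qquad a=(u^{k-1}u_x)\circ y .
\]
The computations of this section are first made up to a time at which $\|u\|_{H^s}$ reaches a fixed level. Then $a$ is bounded and the stochastic Fubini theorem applies. The resulting bounds do not depend on the level.

By \eqref{conservation} and Lemma \ref{chain},
\begin{equation}\label{n}
{\rm d}n=a\,n\,(\sigma\dd W-{\rm d}t),\qquad n(0)=m_0 .
\end{equation}
So $n$ is $m_0$ times a positive exponential, and $|n|$ solves the same equation. For a bounded Borel set $I$, let $Y_I=\int_I|n|\dd\xi$, and let $a_I$ be the mean of $a$ over $I$ with weight $|n|$. Then
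\begin{equation}\label{Y}
{\rm d}Y_I=a_IY_I\,(\sigma\dd W-{\rm d}t).
\end{equation}
Since $|G'|=G$, we also have
\begin{equation}\label{slope}
\max\{|u|,|u_x|\}(t,x)\le(G\star|m|)(t,x)=\frac12\int_\R{\rm e}^{-|x-y(t,\xi)|}|n(t,\xi)|\dd\xi .
\end{equation}

\subsection{Global existence}
Fix $T>0$. Let $\widetilde\p$ be the measure, equivalent to $\p$ on $\mathcal F_T$, under which $W_t-t/\sigma$ is a Brownian motion on $[0,T]$. By \eqref{Y}, each $Y_I$ is a nonnegative local martingale under $\widetilde\p$. As $m_0$ need not be integrable, we separate a large core from a small tail by a shell of small mass.

\textbf{Step 1: Decomposition.} For an integer $j\ge1$, let $\mu_j=\int_{|\xi|\le2j^{k+1}}|m_0|\dd\xi$. H\"older's inequality gives, for every $L$,
\[
\mu_j\le\|m_0\|_{L^1(-L,L)}+2j\,\|m_0\|_{L^{1+1/k}(|\xi|>L)} .
\]
Hence $\mu_j=o(j)$. The set $\{j^{k+1}\le|\xi|<2j^{k+1}\}$ is a union of $j$ shells of width $j^k$. One of them, $I_2=\{r\le|\xi|<r+j^k\}$, satisfies $Y_{I_2}(0)\le\mu_j/j$. Put $I_1=\{|\xi|<r\}$ and $I_3=\{|\xi|\ge r+j^k\}$.

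Fix $\kappa>0$ with $\kappa(2+{\rm e}^T)\le1$ and $4T\kappa\le1$. Let $\zeta$ be the first time before $T\wedge\tau^*$ at which one of the following holds, with $\zeta=\infty$ if there is none:
\begin{equation}\label{four}
Y_{I_1}\ge\kappa j,\qquad Y_{I_2}\ge\kappa,\qquad \int_{I_3}n^2\dd\xi\ge\kappa^2,\qquad \sup_{\xi\in I_3}(G\star|m|)(t,y(t,\xi))\ge1 .
\end{equation}
These four quantities are continuous in time, and for large $j$ they start below their thresholds.

\textbf{Step 2: The fourth condition is not reached at $\zeta$.} Let $j$ be large, $t\le\zeta$ and $t<T\wedge\tau^*$. By \eqref{slope}, on $I_3$ we have $|a|\le1$ and $|y-\xi|\le T$. By the Cauchy--Schwarz inequality, $I_3$ contributes at most $\frac12{\rm e}^T\kappa$ to the right side of \eqref{slope}. Therefore
\begin{equation}\label{supbound}
\|G\star|m|\|_\infty\le\tfrac12\kappa(j+1+{\rm e}^T)\le\kappa j .
\end{equation}
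It follows that every characteristic has moved by at most $T(\kappa j)^k\le j^k/4$. So $y(t,I_1)$ and $y(t,I_3)$ are at distance at least $j^k/2$, and on $y(t,I_3)$,
\[
G\star|m|\le\tfrac12\kappa\big(j{\rm e}^{-j^k/2}+1+{\rm e}^T\big)\le\tfrac12 .
\]

\textbf{Step 3: The other three conditions are unlikely.} Up to $\zeta$ we have $|a|\le1$ on $I_3$. By \eqref{n} and It\^o's formula, ${\rm e}^{-\sigma^2t}\int_{I_3}n^2\dd\xi$ is then a nonnegative local supermartingale under $\widetilde\p$. The maximal inequality, applied to this process and to $Y_{I_1}$ and $Y_{I_2}$, yields
\[
\widetilde\p\{\zeta<\infty\}\le\frac{2\mu_j}{\kappa j}+\frac{{\rm e}^{\sigma^2T}}{\kappa^2}\int_{|\xi|\ge j^{k+1}}m_0^2\dd\xi\longrightarrow0\qquad(j\to\infty).
\]
On $\{\zeta=\infty\}$, \eqref{slope} and \eqref{supbound} bound $\|u\|_{W^{1,\infty}}$ on $[0,T\wedge\tau^*)$, so $\tau^*\ge T$ by Proposition \ref{local}. Thus $\{\tau^*<T\}$ is null for $\widetilde\p$, and hence for $\p$. Since $T$ is arbitrary, the solution is global.

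\textbf{Step 4: Proof of \eqref{L1bound}.} Under $\p$, the drift of $Y_I^{1/2}$ is
\[
\Big(-\frac{a_I}2-\frac{\sigma^2a_I^2}8\Big)Y_I^{1/2}\le\frac1{2\sigma^2}Y_I^{1/2}.
\]
So ${\rm e}^{-t/(2\sigma^2)}Y_I^{1/2}$ is a nonnegative supermartingale. We apply the maximal inequality and let $I$ increase to $\R$. \qed

\section{Lagrangian variables and Lyapunov functions}\label{sec:lagrange}

In this section and the next we are in the setting of Theorem \ref{Thm2}. Replacing $W$ by $-W$ if necessary, we take $\sigma>0$. We write
\[
u=u^\sigma,\qquad u_0=u_0^\sigma,\qquad \e=\sigma/2,\qquad \Lambda=1+\|u_0'\|_\infty,\qquad E(t)=\|u(t)\|_{H^1}^2 .
\]
Thus $\e\le\e\Lambda\le\delta$. The positive constants $C$ and $c$ depend only on $T$ and $\|\bu_0\|_{H^1}$. We may assume that $\delta$ is smaller than any given constant of this kind, since otherwise assertion {\bf(i)} is trivial. We use the weight and norm
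\[
w(\xi)=\big(1+\bu_0'(\xi)^2\big)^{1/2},\qquad \|v\|_w=\|wv\|_2 .
\]
On every unit interval the $L^2$-norm of $w$ is at most $C$. Hence
\begin{equation}\label{weight}
\sup_{\eta\in\R}\|{\rm e}^{-|\cdot-\eta|}\|_w\le C,\qquad \|v\|_w\le C\|v\|_{H^1}.
\end{equation}

\subsection{The equations along characteristics}
Let $y$ be the flow of $u$, and define
\begin{gather*}
U=u\circ y,\qquad q=u_x\circ y,\qquad \alpha=\sqrt{y_\xi},\qquad \beta=q\alpha,\\
P=P[u]\circ y,\qquad Q=P[u]_x\circ y,\qquad N=U^2-P,\qquad S=R[u]\circ y-U^2 .
\end{gather*}
The variable $\sqrt{y_\xi}$ is familiar from the Hunter--Saxton equation \cite{Le}. Differentiating \eqref{velocity} in $x$ gives
\[
{\rm d}u_x+uu_{xx}\dd t=\big(u^2-P[u]-\tfrac12u_x^2\big)\dd t+\e\big(u_x^2+R[u]-u^2\big)\dd W .
\]
We apply Lemma \ref{chain} to $u$ and $u_x$ and use $\partial_ty_\xi=qy_\xi$. This gives
\begin{align}
{\rm d}U&=-Q\dd t+\e\,R[u]_x\circ y\dd W,&{\rm d}q&=\big(N-\tfrac12q^2\big)\dd t+\e(q^2+S)\dd W,\label{Uq}\\
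{\rm d}\alpha&=\tfrac12\beta\dd t,&{\rm d}\beta&=N\alpha\dd t+\e(q\beta+S\alpha)\dd W.\label{ab}
\end{align}
A change of variables shows that $\|U\alpha\|_2=\|u\|_2$ and $\|\beta\|_2=\|u_x\|_2$. With $f=U^2\alpha^2+\frac12\beta^2$, it also gives
\begin{equation}\label{PQ}
P(\xi)=\frac12\int_\R{\rm e}^{-|y(\xi)-y(\eta)|}f(\eta)\dd\eta,\qquad
Q(\xi)=-\frac12\int_\R{\rm sgn}(\xi-\eta)\,{\rm e}^{-|y(\xi)-y(\eta)|}f(\eta)\dd\eta .
\end{equation}
The same identities hold with bars, because $\bb=0$ wherever $\ba=0$.

The inequality ${\rm e}^xu^2(x)\le\int_{-\infty}^x{\rm e}^z(2u^2+u_x^2)\dd z$ and its reflection give $u^2\le2P[u]$. Consequently
\begin{equation}\label{pointwise}
|Q|+|N|+|S|+|R[u]_x\circ y|\le8P,\qquad P\le E/2,\qquad \int_\R P\alpha^2\dd\xi\le E .
\end{equation}
In the same way, $|\bar N|\le\bar P\le\frac12\|\bu_0\|^2_{H^1}$ for all times.

We compare the two solutions through
\[
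e(t)=\|\beta^2-\bb^2\|_1,\qquad D(t)=\int_0^t\big(\|U-\bar U\|_w+\|P-\bar P\|_w+\|Q-\bar Q\|_w\big)\dd t' .
\]
Let $d\in(0,1]$. It will be fixed in Lemma \ref{gronwall}, and until then no constant depends on it. Define
\begin{equation}\label{theta}
\theta=T\wedge\inf\Big\{t\ge0:\ \|u-\bu\|_2+\|u-\bu\|_\infty\ge1,\ \text{ or }\int_0^te^2\dd t'\ge1,\ \text{ or }D(t)\ge d\Big\}.
\end{equation}
Since $\|u_x\|_2^2\le\|\bu_x\|_2^2+e$, on $[0,\theta]$ we have
\begin{equation}\label{apriori}
\|u\|_2+\|u\|_\infty+|y-\xi|+|\bar y-\xi|\le C,\qquad \int_0^\theta E^2\dd t\le C .
\end{equation}
In particular, the kernels in \eqref{PQ} are bounded by $C{\rm e}^{-|\xi-\eta|}$. So \eqref{weight} gives
\begin{equation}\label{Pw}
\|P\|_w\le CE\ \text{ on }[0,\theta],\qquad \|\bar P\|_w\le C\ \text{ on }[0,T].
\end{equation}

\subsection{The characteristics of the dissipative solution}

\begin{Lemma}\label{det}
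There are constants $t_0,c_0\in(0,1]$ such that, for almost every $\xi$ and all $t\le T$ with $t<\tau=\tau(\xi)$, we have $\ba+|\bb|\le Cw$ and
\begin{align}
&\ba\ge c_0(1+wt)&&\text{if }\tau-t>t_0,\label{regular}\\
&\bb\le-c_0w,\quad c_0w(\tau-t)\le\ba\le Cw(\tau-t)&&\text{if }\tau-t\le t_0.\label{terminal}
\end{align}
Moreover, $\bb^*:=\sup_{t\le T}|\bb|$ and $B:=\{\xi:\tau(\xi)\le T+t_0\}$ satisfy $\|\bb^*\|_2+\|w\one_B\|_2\le C$.
\end{Lemma}

\begin{proof}
Since $\bar N$ is bounded, \eqref{detODE} gives $cw\le(\ba^2+\bb^2)^{1/2}\le Cw$. The slope $\bar q=\bb/\ba$ solves $\bar q_t=\bar N-\bar q^2/2$. If $\tau<\infty$, it tends to $-\infty$ as $t\uparrow\tau$. Put $\ell=\max\{4,2\|\bu_0\|_{H^1}\}$ and $t_0=1/\ell$. Wherever $|\bar q|\ge\ell$, we have $\frac14\le(1/\bar q)_t\le\frac34$. This has three consequences:
\begin{itemize}
\item if $\bar q(t)\le-\ell$, then $\frac14(\tau-t)\le1/|\bar q(t)|\le\frac34(\tau-t)$;
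\item if $\bar q(t)>-\ell$, then $\tau-t\ge4/(3\ell)>t_0$;
\item if $\bar q(t)>\ell$, then $\bar q>\ell$ on $[0,t]$ and $1/\bar q(t)\ge1/w+t/4$.
\end{itemize}
The first two give \eqref{terminal}. If $\tau-t>t_0$, the first and third give $-4\ell\le\bar q\le\max\{\ell,(1/w+t/4)^{-1}\}$. Then $(1+\bar q^2)^{1/2}\le Cw/(1+wt)$, which gives \eqref{regular}.

Finally, $\bb^*\le|\bu_0'|+Cw\int_0^T\bar P\dd t$, which is bounded in $L^2$ by \eqref{Pw}. By \eqref{terminal}, $w\one_B\le C\bb^*$.
\end{proof}

\subsection{Lyapunov functions}
Let $\Phi$ be a piecewise $C^2$ function with locally Lipschitz derivative. By \eqref{Uq} and It\^o's formula,
\begin{equation}\label{Ito}
{\rm d}\big(\Phi(q)\alpha^2\big)=\Big[\LL\Phi+N\Phi'+\e^2\big(q^2S+\tfrac12S^2\big)\Phi''\Big]\alpha^2\dd t+\e\,\Phi'(q)(q^2+S)\alpha^2\dd W,
\end{equation}
where
\[
\LL\Phi(q)=\tfrac12\e^2q^4\Phi''(q)-\tfrac12q^2\Phi'(q)+q\Phi(q).
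\]
In the next lemma, $\Phi_+$ and $\Phi_-$ are truncated energies in the spirit of \cite{XZ}. The function $\Psi$ will bound the time integral of the future energy of a characteristic. It is essential that $\Psi$ grows only linearly as $q\to-\infty$.

\begin{Lemma}\label{lyapunov}
Let $0<\e\le1/2$. There are nonnegative functions $\Phi_+,\Phi_-,\Psi$ of the above regularity such that, with absolute constants:
\begin{enumerate}[label={\bf(\alph*)}]
\item each $\Phi\in\{\Phi_+,\Phi_-,\Psi\}$ satisfies $|\Phi'|+\e^2(1+q^2)|\Phi''|\le C(1+\Phi)$;
\item $\Phi_\pm=0$ for $\pm q\le0$, $\ \pm\Phi_\pm'\ge c\min\{|q|,\e^{-2}\}$ for $\pm q\ge0$, and
\[
\Phi_\pm\le C(q^2+\e^2q_+^4),\qquad \LL\Phi_\pm\le C\Phi_\pm;
\]
\item $c(1+|q|)\le\Psi\le C(1+|q|+q_+^2+\e^2q_+^4)$ and $\LL\Psi\le C\Psi-q^2/16$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\textbf{Step 1: Negative slopes.} Let $1\le\ell\le1/(4\e^2)$ and $p=(-q)_+$, and put $\varphi_\ell=\ell p^2/(\ell+p)$. For $q<0$, the derivatives in $q$ are
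\[
\varphi_\ell'=-\frac{\ell p(2\ell+p)}{(\ell+p)^2},\qquad \varphi_\ell''=\frac{2\ell^3}{(\ell+p)^3}.
\]
Therefore
\[
\LL\varphi_\ell=-\frac{\ell p^4}{2(\ell+p)^2}+\frac{\e^2\ell^3p^4}{(\ell+p)^3}\le-\frac{\ell p^4}{4(\ell+p)^2}.
\]
We also have $\frac12\min\{p,\ell\}\le|\varphi_\ell'|\le2\sqrt{\varphi_\ell}$, $\varphi_\ell''\le2$ and $q^2\varphi_\ell''\le2\varphi_\ell$. So every $\varphi_\ell$ satisfies {\bf(a)}, and $\Phi_-:=\varphi_{1/(4\e^2)}$ satisfies {\bf(b)}. For $\ell=1$ we get $\LL\varphi_1\le(1-p^2)/16$.

\textbf{Step 2: Positive slopes.} In the variable $z=\e^2q>0$ we have $\LL=\e^{-2}\mathcal A$, where $\mathcal A=\frac12z^4\partial_z^2-\frac12z^2\partial_z+z$. A direct computation gives
\[
\mathcal A\,{\rm e}^{-1/z}=0,\qquad \mathcal A(z^2+4z^3)=-z^4+12z^5,\qquad \mathcal A(z+\sqrt z)=-\tfrac18z^{5/2}+\tfrac12z^2+\tfrac34z^{3/2}.
\]
Fix $\chi\in C^2([0,\infty))$ with $\chi'>0$ on $(0,\infty)$, equal to $z^2+4z^3$ for $z\le1/12$ and to $z+\sqrt z$ for $z\ge1$. The function $\mathcal A\chi+z^2\one_{z\ge1}$ is nonpositive for small $z$ and for large $z$. It is therefore at most $C{\rm e}^{-1/z}$. For $q>0$ define
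\[
\Phi_+=\e^{-4}\chi(z)+V,\qquad V=\e^{-6}{\rm e}^{-1/z}.
\]
Then $\LL\Phi_+=\e^{-6}\mathcal A\chi\le CV-\e^{-2}q^2\one_{z\ge1}$. For $z\le1$ we have $q^2\le C\Phi_+$. Together these give
\[
\LL\Phi_+\le C\Phi_+-q_+^2 .
\]
The other claims in {\bf(b)} follow from $\chi'\ge c\min\{z,1\}$, $\chi\le Cz^2$ and ${\rm e}^{-1/z}\le Cz^4$.

The term $\e^{-4}\chi(z)$ satisfies {\bf(a)}, because $\chi'\le C\min\{z,1\}$, $\chi\ge c\min\{z^2,z\}$, $|\chi''|\le C$ and $z^2|\chi''|\le C\chi$. For $V$, the derivatives in $q$ are $V'=\e^2z^{-2}V$ and $V''=\e^4(z^{-4}-2z^{-3})V$. Hence
\[
|V'|+\e^2(1+q^2)|V''|\le C\big(1+(\e/z)^4\big)V .
\]
The right side is at most $CV$ if $z\ge\e$, and at most $Cz^{-6}{\rm e}^{-1/z}\le C$ if $z\le\e$.

\textbf{Step 3.} Put $\Psi=1+\varphi_1+\Phi_+$. Since $\LL1=q$, Steps 1 and 2 give {\bf(a)} and {\bf(c)} for $\Psi$.
\end{proof}

By {\bf(a)} and \eqref{pointwise}, for each of these three functions the bracket in \eqref{Ito} is at most
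\begin{equation}\label{bracket}
\LL\Phi+C(1+E)P\,(1+\Phi).
\end{equation}
We absorb such terms with the factor $\gamma(t)=\exp\big(-C_1\int_0^t(1+E^2)\dd t'\big)$, where $C_1$ is a large absolute constant. By \eqref{apriori}, $c\le\gamma\le1$ on $[0,\theta]$.

We will integrate \eqref{Ito} in $\xi$. While $\|u\|_{H^s}$ stays below a fixed level, the stochastic integrand is bounded in $L^1\cap L^\infty({\rm d}\xi)$. So we may use the stochastic Fubini theorem on bounded intervals and pass to $\R$ by dominated convergence.

\section{Proof for Theorem \ref{Thm2}}\label{sec:selection}

\subsection{Tracked and lost characteristics}
Assume $\e\le t_0$. For almost every $\xi$, define the stopping time
\begin{equation}\label{rho}
\rho(\xi)=\theta\wedge(\tau(\xi)-\e)_+\wedge\inf\Big\{t\ge0:\ |\beta-\bb|\ge\tfrac12c_0w\ \text{ or }\ |\alpha-\ba|\ge\tfrac12\ba\Big\}.
\end{equation}
It is jointly measurable in $\xi$ and $\omega$. For $0<t\le\theta$, we call $\xi$ \emph{lost} at time $t$ if it belongs to $L_t:=\{\xi:\rho(\xi)<t\}$, and \emph{tracked} otherwise. If $\rho(\xi)>0$, then
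\begin{equation}\label{tracked}
\tfrac12\ba\le\alpha\le\tfrac32\ba\ \text{ and }\ \alpha+|\beta|\le Cw\ \text{ on }[0,\rho],\qquad w\le2\Lambda .
\end{equation}
The last bound holds because $w\le\Lambda+|u_0'-\bu_0'|\le\Lambda+w/2$.

The direct effect of the noise is measured by the martingales
\[
M(t,\xi)=\e\int_0^{t\wedge\rho}(q\beta+S\alpha)\dd W,\qquad \widetilde M(t,\xi)=\e\int_0^{t\wedge\theta}R[u]_x\circ y\dd W .
\]
Put $M^*=\sup_{t\le T}|M|$ and $J=\int_0^\rho|M|\dd t$, and define the random variable
\[
H=\delta+\|J\|_2+\|M^*\|_2^2+\sup_{t\le T}\|\widetilde M\|_w .
\]

\begin{Lemma}\label{noise}
We have $\E H\le C\delta$.
\end{Lemma}

\begin{proof}
Doob's inequality, \eqref{pointwise}, \eqref{apriori} and \eqref{Pw} give $\E\sup_t\|\widetilde M\|_w^2\le C\e^2$.

Let $t<\rho$. If $\tau-t>t_0$, then \eqref{regular} and \eqref{tracked} give $|q|\le Cw\le C\Lambda$. If $\tau-t\le t_0$, then $\xi\in B$, and \eqref{terminal} gives $|q\beta|\le Cw/(\tau-t)$. Set $\nu(\xi)=\E\int_0^\theta(\beta^2+S^2\alpha^2)\dd t$. By \eqref{pointwise} and \eqref{apriori}, $\|\nu\|_1\le C$. Since $\rho\le(\tau-\e)_+$, the It\^o isometry yields
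\[
\E M(t,\xi)^2\le C\e^2\Big(\Lambda^2\nu+\frac{w^2\one_B}{\max\{\tau-t,\e\}}\Big).
\]
By Doob's inequality and Lemma \ref{det}, $\E\|M^*\|_2^2\le C(\e^2\Lambda^2+\e)\le C\delta$. As $(\tau-t)^{-1/2}$ is integrable near $t=\tau$, Minkowski's inequality gives
\[
(\E J^2)^{1/2}\le\int_0^{\tau\wedge T}(\E M^2)^{1/2}\dd t\le C\e\big(\Lambda\sqrt\nu+w\one_B\big).
\]
Hence $\E\|J\|_2^2\le C\delta^2$.
\end{proof}

For $t\le\theta$ put
\[
g(t)=|u_0'-\bu_0'|+w\int_0^t|N-\bar N|\dd t',\qquad \Gamma(t)=J+\int_0^tg\dd t',\qquad \Theta(t)=H+\int_0^tD\dd t'+D(t)^2 .
\]
All three are nondecreasing in $t$. Since $U$ and $\bar U$ are bounded, $\|g(t)\|_2\le\delta+CD(t)$. Therefore
\begin{equation}\label{norms}
\|\Gamma(t)\|_2+\|M^*+g(t)\|_2^2\le C\Theta(t).
\end{equation}
The equations for $y$ and $U$, together with \eqref{weight}, give
\begin{equation}\label{yU}
\|y-\bar y\|_w\le D,\qquad \|U-\bar U\|_w\le C(H+D).
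\end{equation}

\begin{Lemma}[Tracked characteristics]\label{track}
For $t\le\theta$,
\[
|\alpha-\ba|(t\wedge\rho)+\int_0^{t\wedge\rho}|\beta-\bb|\dd t'\le C\Gamma(t),\qquad |\beta-\bb|(t\wedge\rho)\le C\big(M^*+g(t)\big).
\]
\end{Lemma}

\begin{proof}
On $[0,\rho]$, equations \eqref{detODE} and \eqref{ab} give $(\alpha-\ba)_t=\frac12(\beta-\bb)$ and
\[
\beta-\bb=M+u_0'-\bu_0'+\int_0^t\big[(N-\bar N)\alpha+\bar N(\alpha-\ba)\big]\dd t' .
\]
By \eqref{tracked}, $|\beta-\bb|\le|M|+Cg+C\int_0^t|\beta-\bb|\dd t'$ there. Gr\"onwall's inequality gives the first estimate. The second follows because $\Gamma\le T(M^*+g)$.
\end{proof}

The lost characteristics are measured by
\[
Z(t)=\int_{L_t}\Psi(q)\alpha^2\dd\xi,\qquad A(t)=\int_0^t\int_{L_{t'}}\beta^2\dd\xi\dd t' .
\]
By Lemma \ref{lyapunov}{\bf(c)},
\begin{equation}\label{Zcontrols}
\int_{L_t}(\alpha^2+\alpha|\beta|)\dd\xi\le CZ(t).
\end{equation}

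\begin{Lemma}[Lost characteristics]\label{lost}
There is a continuous local martingale $\MM$ with $\MM(0)=0$ such that, for $t\le\theta$,
\begin{gather}
\int_{L_t}w\ba(t)\dd\xi+\int_0^t\int_{L_{t'}}\bb^2\dd\xi\dd t'\le C\Theta(t),\label{lostdet}\\
Z(t)+A(t)\le C\Theta(t)+\MM(t).\label{lostrandom}
\end{gather}
\end{Lemma}

\begin{proof}
To each $\xi\in L_\theta$ we assign a cost $\kappa(\xi)$ such that
\begin{equation}\label{cost}
\big(\Psi(q)\alpha^2\big)(\rho)+\sup_{\rho\le t\le T}w\ba(t)+\int_\rho^T\bb^2\dd t\le C\kappa,\qquad \int_{L_t}\kappa\dd\xi\le C\Theta(t).
\end{equation}

\textbf{Case 1: $|\beta-\bb|(\rho)\ge c_0w/2$.} Put $\kappa=|\beta-\bb|^2(\rho)$. Then $w^2\le C\kappa$, which bounds the two terms with bars. We also have $(\alpha^2+\beta^2)(\rho)\le C\kappa$.

Next we check that $q(\rho)\le C\Lambda$. This is clear if $\rho=0$. If $\rho>0$, then $|\beta-\bb|(\rho)=c_0w/2$ by continuity. When $\tau-\rho\le t_0$, \eqref{terminal} gives $q(\rho)<0$. When $\tau-\rho>t_0$, \eqref{regular} and \eqref{tracked} give $q(\rho)\le Cw\le C\Lambda$.

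Since $\e\Lambda\le1$, Lemma \ref{lyapunov}{\bf(c)} now gives $\Psi(q)\alpha^2\le C(\alpha^2+\beta^2)\le C\kappa$ at time $\rho$. For $\xi\in L_t$, Lemma \ref{track} gives $\kappa\le C(M^*+g(t))^2$.

\textbf{Case 2: $|\beta-\bb|(\rho)<c_0w/2$.} Put $\kappa=w\ba(\rho)$. In this case either $\rho=(\tau-\e)_+$ or $|\alpha-\ba|(\rho)=\ba(\rho)/2$. Both alternatives force $\tau-\rho\le t_0$. For the second, this is because $|\alpha-\ba|(\rho)\le c_0w\rho/4$, which is incompatible with \eqref{regular}.

So $\xi\in B$, and \eqref{terminal} applies from time $\rho$ on. It bounds the two terms with bars by $Cw^2(\tau-\rho)\le C\kappa$. It also gives $\beta(\rho)<0$, so that $\Psi(q)\alpha^2\le C(\alpha^2+\alpha|\beta|)\le C\kappa$ at time $\rho$. Under either alternative, $\ba(\rho)\le C\e w+2|\alpha-\ba|(\rho)$. For $\xi\in L_t$, Lemma \ref{track} therefore gives $\kappa\le Cw\one_B(\e w+\Gamma(t))$.

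The two cases, \eqref{norms} and Lemma \ref{det} prove \eqref{cost}, and \eqref{lostdet} follows.

By \eqref{Ito}, \eqref{bracket} and Lemma \ref{lyapunov}{\bf(c)},
\[
{\rm d}\big(\gamma\Psi(q)\alpha^2\big)+\tfrac1{16}\gamma\beta^2\dd t\le\e\gamma\,\Psi'(q)(q^2+S)\alpha^2\dd W .
\]
We integrate over $[\rho(\xi),t]$ and then over $\xi\in L_t$. By \eqref{cost},
\[
c\big(Z(t)+A(t)\big)\le C\Theta(t)+\e\int_0^t\gamma\Big(\int_{L_{t'}}\Psi'(q)(q^2+S)\alpha^2\dd\xi\Big)\dd W .
\]
The set $L_\theta$ has finite measure, since $\kappa\ge c$ on $L_\theta\setminus B$. So $Z$ has bounded left-continuous paths, and the inequality holds almost surely for all $t\le\theta$ at once. This is \eqref{lostrandom}.
\end{proof}

\subsection{The error up to the stopping time}
Put
\[
X(t)=D(t)+Z(t)+A(t)+\int_0^te\dd t',\qquad \X=H+\sup_{t\le\theta}X(t).
\]

\begin{Lemma}\label{gronwall}
The constant $d$ can be chosen so that $\p\{\X>\lambda\}\le C\delta/\lambda$ for all $\lambda>0$.
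\end{Lemma}

\begin{proof}
Let $t\le\theta$. From \eqref{PQ} and \eqref{apriori},
\[
\big(|P-\bar P|+|Q-\bar Q|\big)(\xi)\le C\int_\R{\rm e}^{-|\xi-\eta|}\Big[|f-\bar f|(\eta)+\big(|y-\bar y|(\xi)+|y-\bar y|(\eta)\big)\bar f(\eta)\Big]\dd\eta .
\]
We have $\|\bar f\|_1\le C$ and $\bar f\le Cw^2$, so $\|(y-\bar y)\bar f\|_1\le C\|y-\bar y\|_w$. With \eqref{weight}, this gives
\begin{equation}\label{PQdiff}
\|P-\bar P\|_w+\|Q-\bar Q\|_w\le C\big(e+\|U^2\alpha^2-\bar U^2\ba^2\|_1+\|y-\bar y\|_w\big).
\end{equation}

On tracked characteristics, $|U\alpha-\bar U\ba|\le C(w|U-\bar U|+\Gamma)$, while $U\alpha$ and $\bar U\ba$ are bounded in $L^2$. On lost characteristics, $|U^2\alpha^2-\bar U^2\ba^2|\le C(\alpha^2+w\ba)$. So \eqref{norms}, \eqref{yU}, \eqref{Zcontrols} and \eqref{lostdet} give
\[
\|U^2\alpha^2-\bar U^2\ba^2\|_1\le C(\Theta+D+Z).
\]
To estimate $e$, we use $|\beta^2-\bb^2|\le2\bb^*|\beta-\bb|+|\beta-\bb|^2$ before time $\rho$, and $|\beta^2-\bb^2|\le\beta^2+\bb^2$ afterwards. Lemmas \ref{det} and \ref{track}, \eqref{norms} and \eqref{lostdet} yield
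\[
\int_0^te\dd t'\le C\Theta(t)+A(t).
\]
We now integrate \eqref{PQdiff} and \eqref{yU} in time, and obtain
\[
D(t)+\int_0^te\dd t'\le C\Big(\Theta(t)+A(t)+\int_0^tZ\dd t'\Big).
\]
Adding a large multiple of \eqref{lostrandom} gives
\[
X(t)\le C_2\Big(H+\int_0^tX\dd t'+D(t)^2\Big)+C_3\MM(t),
\]
with constants $C_2\ge1$ and $C_3$ that do not depend on $d$. Choose $d=1/(2C_2)$. Then $C_2D^2\le X/2$ on $[0,\theta]$, and this term can be absorbed on the left. Lemmas \ref{onesided} and \ref{noise} complete the proof.
\end{proof}

\begin{Lemma}\label{euler}
On $[0,\theta]$ we have $\|y-\bar y\|_\infty+\|u-\bu\|_2+\|u-\bu\|_\infty^2\le C\X$.
\end{Lemma}

\begin{proof}
The case $t=0$ is clear, so let $t>0$. Note that $\Theta\le C\X$. Let $I$ be a unit interval. We use Lemma \ref{track} and \eqref{norms} on tracked characteristics, and \eqref{Zcontrols} and \eqref{lostdet} on lost ones. This gives
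\[
\int_I|\alpha^2-\ba^2|\dd\xi\le C\X,\qquad \int_I|\alpha\beta-\ba\bb|\dd\xi\le C(\X+\X^{1/2}).
\]
The integrands are $|(y-\bar y)_\xi|$ and $|(U-\bar U)_\xi|$. We have $\|v\|_{L^\infty(I)}\le\|v\|_{L^2(I)}+\|v'\|_{L^1(I)}$, and $U-\bar U$ is bounded. So \eqref{yU} implies
\[
\|y-\bar y\|_\infty\le C\X,\qquad \|U-\bar U\|_\infty\le C\X^{1/2}.
\]
At the point $x=y(t,\xi)$,
\[
|u-\bu|(x)\le|U-\bar U|(\xi)+\int_{|x'-x|\le C\X}|\bu_x(x')|\dd x' .
\]
As a function of $x$, the last term has $L^\infty$-norm at most $C\X^{1/2}$ and $L^2$-norm at most $C\X$. For the first term, ${\rm d}x=\alpha^2\dd\xi$ and
\[
\int_\R|U-\bar U|^2\alpha^2\dd\xi\le C\|U-\bar U\|_w^2+C\|U-\bar U\|_\infty^2Z\le C\X^2 .\qedhere
\]
\end{proof}

\subsection{Removing the stopping time}
Lemma \ref{gronwall} controls $e$ in $L^1(0,\theta)$, whereas \eqref{theta} requires control in $L^2(0,\theta)$. This is where the bursts of energy have to be estimated.

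\begin{Lemma}\label{bursts}
Outside an event of probability $C\delta^{1/2}$,
\begin{equation}\label{e2}
\int_0^\theta e^2\dd t\le C\big(\delta^{-1/2}\X+\delta\big).
\end{equation}
Moreover, $\p\{\theta<T\}\le C\delta^{1/2}$.
\end{Lemma}

\begin{proof}
Define
\[
\HH_\pm=\int_\R\Phi_\pm(q)\alpha^2\dd\xi,\qquad E_\pm=\int_{\{\pm q\ge\e^{-2}\}}\beta^2\dd\xi,\qquad K_\pm=\int_\R\Phi_\pm'(q)(q^2+S)\alpha^2\dd\xi .
\]
Lemma \ref{lyapunov}{\bf(b)} and $\e\Lambda\le1$ give $\HH_\pm(0)\le C$. By \eqref{Ito}, \eqref{bracket}, \eqref{pointwise} and \eqref{apriori},
\[
0\le\gamma\HH_\pm\le C+\MM_\pm\ \text{ on }[0,\theta],\qquad \MM_\pm(t):=\e\int_0^t\gamma K_\pm\dd W .
\]
We apply the second part of Lemma \ref{onesided} with $\lambda=\delta^{-1/2}$. Outside an event of probability $C\delta^{1/2}$,
\begin{equation}\label{good}
\sup_{t\le\theta}\HH_\pm\le C\delta^{-1/2},\qquad \e^2\int_0^\theta K_\pm^2\dd t\le C\delta^{-1}.
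\end{equation}
Each of $\Phi_+'$ and $\Phi_-'$ has a fixed sign, so there is no cancellation in the main part of $K_\pm$. By Lemma \ref{lyapunov}{\bf(a)},{\bf(b)} and \eqref{pointwise},
\[
c\,\e^{-2}E_\pm\le\Big|\int_\R\Phi_\pm'(q)q^2\alpha^2\dd\xi\Big|\le|K_\pm|+CE(1+\HH_\pm).
\]
Thus \eqref{good} and \eqref{apriori} imply $\int_0^\theta E_\pm^2\dd t\le C\e^2/\delta\le C\delta$.

For $|q|\le\e^{-2}$ we have $q^2\le C(\Phi_++\Phi_-)$. So, when \eqref{good} holds,
\[
e\le\|\beta\|_2^2+\|\bb\|_2^2\le C\delta^{-1/2}+E_++E_- .
\]
Multiplying by $e$ and using Young's inequality, we get $e^2\le C\delta^{-1/2}e+(E_++E_-)^2$. Since $\int_0^\theta e\dd t\le\X$, this proves \eqref{e2}.

Suppose that \eqref{e2} holds and that $\X\le c\,\delta^{1/2}$, with $c$ and $\delta$ small. By Lemma \ref{euler}, all three quantities in \eqref{theta} are strictly below their thresholds at time $\theta$. They are continuous in time, so $\theta=T$. Finally, $\p\{\X>c\,\delta^{1/2}\}\le C\delta^{1/2}$ by Lemma \ref{gronwall}.
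\end{proof}

\subsection{Proof for (i) and (ii): Convergence}
We have $\big|\|u_x\|_2^2-\|\bu_x\|_2^2\big|\le e$. So Lemma \ref{euler} gives $\mathrm{Err}\le C\X$ on $\{\theta=T\}$, and {\bf(i)} follows from Lemmas \ref{gronwall} and \ref{bursts}.

If $\delta\to0$, then every sequence $\sigma\to0$ has a subsequence along which $\mathrm{Err}\to0$ almost surely. Along it, $u^\sigma\to\bu$ in $C([0,T];L^2\cap L^\infty)$, and the norms in $L^2(0,T;H^1)$ converge. In this Hilbert space the convergence is therefore weak, and then strong.

For the mollified data, $u_0^\sigma\to\bu_0$ in $H^1$ and $\|\partial_xu_0^\sigma\|_\infty=O(\sigma^{-1/2})$. Hence $\delta\to0$, and {\bf(ii)} is proved.

\subsection{Proof for (iii): Sharpness}
Now $\delta=\Lambda\sigma$ with $\Lambda$ fixed, so the upper bound follows from {\bf(i)}. In the proof of the lower bound, constants may also depend on $\bu_0$.

At a maximum point of $|\bu_0|$ we have $\bu_0^2-\bu_0'^2>0$. Hence $h(\bu_0)\ne0$, and we can fix $\psi\in C_c^\infty$ with $\|\psi\|_2=1$ and $(h(\bu_0),\psi)_{L^2}\ne0$. Testing the two equations with $\psi$ gives
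\[
(u-\bu,\psi)_{L^2}(t)=V^\sigma(t)+\sigma\,\mathcal G^\sigma(t),\qquad \mathcal G^\sigma(t)=\int_0^t(h(u),\psi)_{L^2}\dd W,
\]
where $V^\sigma$ is the time integral of the difference of the drifts. For a bounded Lipschitz function $\phi$,
\[
\Big|\int_\R\phi\,(u_x^2-\bu_x^2)\dd x\Big|=\Big|\int_\R\big(\phi(y)\beta^2-\phi(\bar y)\bb^2\big)\dd\xi\Big|\le C_\phi\big(e+\|y-\bar y\|_\infty\big).
\]
We take $\phi=G\star\psi'$ and use Lemma \ref{euler}. On $\{\theta=T\}$ this gives
\[
|\partial_tV^\sigma|+|(h(u)-h(\bu),\psi)_{L^2}|\le C(e+\X).
\]
So on this event $V^\sigma$ has total variation at most $C\X$. By Lemmas \ref{gronwall} and \ref{bursts}, $\int_0^Te^2\dd t\to0$ in probability. Hence $\mathcal G^\sigma$ converges uniformly in probability to $\mathcal G=\int_0^\cdot(h(\bu),\psi)_{L^2}\dd W$.

By \eqref{admissible} and weak continuity, $\bu(t)\to\bu_0$ in $H^1$ as $t\to0$. The integrand of $\mathcal G$ is therefore nonzero near $t=0$, and $\mathcal G$ has infinite variation almost surely.

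Let ${\rm Var}_n$ be the variation over the partition of $[0,T]$ into $2^n$ equal intervals. On $\{\theta=T\}$,
\[
{\rm Var}_n(\mathcal G^\sigma)\le2^{n+1}\sigma^{-1}\sup_{t\le T}\|u-\bu\|_2+C\sigma^{-1}\X .
\]
By Lemma \ref{gronwall}, for all $\eta,\lambda>0$,
\[
\limsup_{\sigma\to0}\p\Big\{\sup_{t\le T}\|u-\bu\|_2\le\eta\sigma\Big\}\le\p\big\{{\rm Var}_n(\mathcal G)\le2^{n+1}\eta+\lambda\big\}+C/\lambda .
\]
We let $\eta\to0$, then $n\to\infty$, and then $\lambda\to\infty$. The right side tends to zero, which proves {\bf(iii)}. \qed

\section{Example: The zero-noise limit for norm-dependent noise}\label{sec:example}

A noise can prevent breaking without selecting a weak solution. Consider
\begin{equation}\label{radial}
{\rm d}u+\big[u^ku_x+F(u)\big]\dd t=\sigma\,r(t,u)\,u\dd W,
\end{equation}
where $r$ is real-valued, measurable, and bounded on bounded subsets of $[0,\infty)\times H^s$. If $r=(1+\|u\|_{W^{1,\infty}})^\vartheta$ with $\vartheta>k/2$, then solutions are global for every $\sigma\ne0$ \cite[Theorem 1.3 and Sect.~5.2]{MRT}.

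\begin{Proposition}
Let $s>5/2$ and $u_0\in H^s$. Suppose that the deterministic $H^s$ solution $v$ has finite lifespan $T^*$, and that \eqref{radial} has a global $H^s$ solution $u^\sigma$ for each $\sigma\ne0$, all with datum $u_0$. Then
\[
\int_{T^*}^\infty\|u^\sigma(t)\|_{H^1}^k\dd t\longrightarrow0\quad\text{in probability as }\sigma\to0 .
\]
\end{Proposition}

\begin{proof}
Let $\mathcal E$ be the stochastic exponential of $\sigma\int r(t,u^\sigma)\dd W$, and let $\mathcal T(t)=\int_0^t\mathcal E^k\dd t'$. The drift is homogeneous of degree $k+1$. So $u^\sigma/\mathcal E$ solves the deterministic equation in the time variable $\mathcal T$. By uniqueness,
\[
u^\sigma(t)=\mathcal E(t)\,v(\mathcal T(t)),\qquad \mathcal T(t)<T^*\quad\text{for all }t .
\]
Since $v$ conserves the $H^1$-norm, the integral in the statement is at most $\|u_0\|_{H^1}^k(T^*-\mathcal T(T^*))$.

Fix $t_1<T^*$ and $\eta\in(0,1)$ with $(1+\eta)t_1<T^*$. As long as $t\le t_1$ and $|\mathcal E^k-1|\le\eta$, the solution stays in a bounded subset of $H^s$ that does not depend on $\sigma$, and $r$ is bounded there. Hence $\mathcal E\to1$ uniformly on $[0,t_1]$ in probability. As $t_1<T^*$ is arbitrary, $\mathcal T(T^*)\to T^*$ in probability.
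\end{proof}

The zero-noise limit of \eqref{radial} is thus $v$ before $T^*$ and zero afterwards. It is not a weak solution unless $v(t)$ tends weakly to zero as $t\uparrow T^*$.

\appendix
\section{Auxiliary results}

The first lemma is a form of the It\^o--Wentzell formula.

\begin{Lemma}\label{chain}
Let $v$ be an adapted process, continuous with values in $H^s$ for some $s>5/2$, and let $y$ be its flow. Let $f,g_1,g_2$ be adapted and continuous with values in $C_0(\R)$. Suppose that ${\rm d}f+(vf)_x\dd t=g_1\dd t+g_2\dd W$ in distributions. Then for each $\xi$,
\[
{\rm d}\big(f(t,y)y_\xi\big)=g_1(t,y)y_\xi\dd t+g_2(t,y)y_\xi\dd W .
\]
\end{Lemma}

\begin{proof}
By stopping, we may assume that all these processes are bounded. Let $j_\eta$ be a smooth compactly supported mollifier and $f^\eta=j_\eta\star f$. The test function $y_\xi\,j_\eta(y-\cdot)$ is adapted and $C^1$ in time. So the product rule gives the formula for $f^\eta$, with $j_\eta\star g_i$ in place of $g_i$ and with an additional drift $r_\eta(t,y)y_\xi$, where
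\[
r_\eta(x)=v_x(x)f^\eta(x)+\int_\R j_\eta'(x-z)\big(v(x)-v(z)\big)f(z)\dd z .
\]
Since $\int zj_\eta'(z)\dd z=-1$, the functions $r_\eta$ are uniformly bounded and tend to zero pointwise as $\eta\to0$. Dominated convergence for Lebesgue and It\^o integrals gives the result.
\end{proof}

The second lemma contains a weak form of the stochastic Gr\"onwall inequality; compare \cite{Sc}.

\begin{Lemma}\label{onesided}
Let $\theta\le T$ be a stopping time, $H\ge0$ an integrable random variable, $C_0\ge0$, and $\MM$ a continuous local martingale with $\MM(0)=0$. Let $X\ge0$ be progressively measurable with bounded paths, and suppose that
\[
X(t)\le H+C_0\int_0^tX\dd t'+\MM(t)\qquad\text{for }t\le\theta .
\]
Then $\p\{\sup_{t\le\theta}X>\lambda\}\le4{\rm e}^{C_0T}\E H/\lambda$ for all $\lambda>0$. If $C_0=0$, then also
\[
\p\Big\{\sup_{t\le\theta}|\MM|\ge\lambda\ \text{ or }\ \langle\MM\rangle_\theta\ge\lambda^2\Big\}\le4\,\E H/\lambda .
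\]
\end{Lemma}

\begin{proof}
Let $Y=C_0\int_0^\cdot X\dd t+\MM$, so that $0\le X\le H+Y$. Let $\zeta$ be the minimum of $\theta$, the first time at which $Y=\lambda$, and a localizing time for $\MM$. Then
\[
\E\big[H+Y(t\wedge\zeta)\big]\le\E H+C_0\int_0^t\E\big[H+Y(t'\wedge\zeta)\big]\dd t' ,
\]
and the left side is at most $\E H+\lambda$. We apply Gr\"onwall's and Markov's inequalities and remove the localization. This gives $\p\{\sup_{t\le\theta}Y\ge\lambda\}\le{\rm e}^{C_0T}\E H/\lambda$, and the first claim follows.

Now let $C_0=0$, so that $Y=\MM\ge-H$. Then $\p\{\sup_{t\le\theta}|\MM|\ge\lambda\}\le2\E H/\lambda$. Let $\zeta$ be the minimum of $\theta$ and the first time at which $|\MM|=\lambda$. Since $\E\MM(\zeta)=0$,
\[
\E\langle\MM\rangle_\zeta=\E\MM(\zeta)^2\le\lambda\,\E|\MM(\zeta)|=2\lambda\,\E(-\MM(\zeta))_+\le2\lambda\,\E H .
\]
Markov's inequality gives the second claim.
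\end{proof}

\end{document}
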